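# The density conjecture for the stochastic sandpile and activated random walk in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the stationary density of the driven-dissipative stochastic sandpile on cubes of $\mathbb Z^d$ converges to the critical density of the fixed-energy model, for every $d\ge1$. The same proof settles the density conjecture for activated random walk in every dimension. We also obtain volume-order large deviations, the hockey stick law and, for activated random walk, a sharp polynomial-to-exponential transition on the torus. The main tool is an approximate, $d$-dimensional form of Forien's "ejector seat" comparison.

## 1. Introduction

Fix $d\ge1$. Every jump is to a uniformly chosen nearest neighbour. We consider two models.

- In the **stochastic sandpile** (SSM, or abelian Manna model), a site with at least two particles topples: two of its particles jump independently.
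- In **activated random walk** (ARW), active particles jump at rate 1 and, when alone, fall asleep at rate $\lambda\in(0,\infty)$. A sleeping particle wakes when another particle arrives. Particles start active.

Each model has a critical density $\rho_c$ [RS]. From i.i.d. Poisson$(\rho)$ particles on $\mathbb Z^d$, it almost surely *fixates* (each site is visited finitely often) if $\rho<\rho_c$, and almost surely stays active if $\rho>\rho_c$.

The *driven-dissipative chain* $(\sigma_t)$ on $Q_n=\{1,\dots,n\}^d$ repeatedly adds a particle at a uniform site and stabilizes, killing particles that leave $Q_n$. It has a unique stationary law $\pi_n$ on $\{0,1\}^{Q_n}$ [LL, CF]. The *density conjecture* [DMVZ, LS] says that the density under $\pi_n$ converges to $\rho_c$.

Write $|\sigma|$ for the number of particles of $\sigma$, and $\sigma(B)$ for the number in $B$.

**Theorem 1.** *The following hold for both models and every $d\ge1$.*

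*(a) For each $\varepsilon>0$ there is $c>0$ such that, for large $n$,*
$$\pi_n\big(\,\big|\,n^{-d}|\sigma|-\rho_c\big|>\varepsilon\big)\le e^{-cn^d}.$$

*(b) For each $\varepsilon>0$ there are $c,C>0$ such that, for large $n$ and every cube $B\subset Q_n$ of side $\ell\ge C\log n$,*
$$\pi_n\big(|\ell^{-d}\sigma(B)-\rho_c|>\varepsilon\big)\le e^{-c\ell^d}.$$

*(c) (Hockey stick.) If the chain starts empty, then $n^{-d}|\sigma_{\lceil\rho n^d\rceil}|\to\min(\rho,\rho_c)$ in probability, for every $\rho>0$.*

*(d) Let $\eta$ be i.i.d. on $\mathbb Z^d$ with mean $\rho$, a finite exponential moment, and $\mathbb P(\eta(0)\ge2)>0$. Then $\eta$ almost surely fixates if $\rho<\rho_c$ and almost surely stays active if $\rho>\rho_c$.*

**Theorem 2.** *Let $\mathcal J$ be the number of jumps needed to stabilize a deterministic configuration $\eta$ on $(\mathbb Z/n\mathbb Z)^d$. For each $\rho\neq\rho_c$ there are $c,C>0$ such that, for large $n$, the following hold with probability at least $1-e^{-cn^d}$.*

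*(a) For both models, if $\rho<\rho_c$ and $|\eta|\le\rho n^d$, then $\mathcal J\le n^C$.*

*(b) For ARW, if $\rho>\rho_c$ and $|\eta|\ge\rho n^d$, then $\mathcal J\ge e^{cn^d}$.*

### Previous results and what is new

For the SSM, $0<\rho_c<1$ is known in all dimensions [RS, ST, HHRR, CFT]. Campailla and Forien [CF] found an exact sampler for the stationary law and computed the limiting stationary density on the complete graph. Campailla, Kaiser, Sava-Huss and Überbacher [CKSU] proved linear mixing on intervals. To my knowledge, the density conjecture for the SSM was open even for $d=1$.

For ARW with $d=1$, Hoffman, Johnson and Junge proved Theorem 1(a), Theorem 1(c) and the transition on the cycle [HJJ1, HJJ2]. Forien [F] gave a second proof of the density and hockey stick conjectures, and Johnson, Junge and Meisel [JJM] proved Theorem 1(b). The complete graph is treated in [JMT, JKM].

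For ARW with $d\ge2$, the lower bound $\liminf n^{-d}\mathbb E_{\pi_n}|\sigma|\ge\rho_c$ follows from Rolla and Tournier [RT]. Exponential fixation time on the torus was known in part of the supercritical region [FG, AFG]. Theorem 1(d) is known for ARW in greater generality [RSZ].

To my knowledge, all the statements for the SSM are new in every dimension, and Theorems 1(a–c) and 2 are new for ARW in every $d\ge2$. We do not address fixation at $\rho=\rho_c$, or biased jumps.

### Method

Forien [F] turns a site into an *ejector seat*, which removes the particles that reach it. This cuts an interval into two independent stationary systems. His exact comparison between the cut and uncut systems uses the ordering of the line.

We cut along a grid of hyperplanes. Each cut site first emits a prescribed number of particles and then acts as an ejector seat. For any deterministic prescription, the blocks are independent and stationary. If the prescription approximates the true odometer, cutting barely changes the density (Section 3).

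As in Forien's entropy reduction argument, we must then keep the number of prescriptions small. We do this by finding a scale at which the final configuration has little Fourier mass (Section 4). This pigeonhole device is familiar from spectral proofs of Szemerédi's regularity lemma.

The union bound over exact boundary values, used in Sections 4.3, 5 and 7, appears for $d=1$ in [JJM]. Parity characters and multiplicative martingales for the SSM appear in [CKSU].

## 2. Preliminaries

Constants $c,C$ may change from line to line. We write $\partial A$ for the outer vertex boundary and $\langle f,g\rangle=\sum_xf(x)g(x)$. Let $P$ be the simple random walk operator, $\Delta=P-I$, and
$$\Gamma\psi(x)=\frac1{2d}\sum_{y\sim x}(\psi(y)-\psi(x))^2=\Delta(\psi^2)(x)-2\psi(x)\Delta\psi(x).$$

For finite $V$, let $G_Vg$ solve $-\Delta G_Vg=g$ in $V$ and vanish outside $V$. Put $\varphi_V=G_V1$. If $V$ is a cube of side $n$, then
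$$\operatorname{dist}(x,V^c)^2\le\varphi_V(x)\le Cn^2,\qquad G_V\delta_z\le Cn,\qquad \mu_i\ge c\,i^{2/d}n^{-2},\tag{1}$$
where $\mu_1\le\mu_2\le\cdots$ are the Dirichlet eigenvalues of $-\Delta$. These bounds are standard. Also,
$$|G_Vg(x)-G_Vg(y)|\le Cn\|g\|_\infty\qquad(x\sim y).\tag{2}$$

To prove (2), extend $G_Vg$ by odd reflections to a $(2n+2)$-periodic function. Its Laplacian is bounded by $\|g\|_\infty$. Couple continuous-time walks from $x$ and $y$, running the differing coordinate independently and the others together. They meet modulo $2n+2$ in mean time $O(n)$, and optional stopping gives (2).

### 2.1. A common representation

Give each site $x$ independent uniform neighbours $Y_{x,1},Y_{x,2},\dots$, called *arrows*. Independently, give it *capacities* $b_x(k)\in\{0,1\}$, $k\ge0$.

- For ARW, the capacities are i.i.d. Bernoulli$(\lambda/(1+\lambda))$. In the usual instruction stacks, $b_x(k)$ records whether a sleep instruction lies between jumps $k$ and $k+1$.
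- For the SSM, $b_x(k)=1\{\omega_x+k\text{ is even}\}$. The actual model has $\omega=0$, and a toppling is two consecutive jumps. We also allow arbitrary parities $\omega$ independent of the arrows.

By *stationary capacities* we mean the ARW capacities, or the SSM capacities with i.i.d. uniform parities.

Fix a finite set $V$ and $\eta:V\to\mathbb N$. An *odometer* is a function $m:V\to\mathbb N$, extended by zero. For $x\in V$ put
$$\sigma[m](x)=\eta(x)-m(x)+\#\{(y,k):k\le m(y),\ Y_{y,k}=x\}.$$
The next jump from $x$ is *legal* if $\sigma[m](x)>b_x(m(x))$. We call $m$ *stabilizing* if no jump in $V$ is legal. Negative values of $\sigma[m]$ are allowed.

A legal sequence never exceeds a stabilizing $m$. Indeed, just before it first did so, at $x$ say, the count at $x$ would be at most $\sigma[m](x)\le b_x(m(x))$. This is the *least action principle*.

Legal sequences terminate almost surely, since random walks leave $V$. Hence all maximal legal sequences have the same odometer $u$, which is the least stabilizing one. Their final configuration is $\sigma=\sigma[u]\in\{0,1\}^V$. The odometer $u$ increases with $\eta$ and with $V$. For i.i.d. initial configurations, almost sure fixation is equivalent to $u(0)$ almost surely staying bounded as $V\uparrow\mathbb Z^d$ [RS].

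Let $\mathcal F_m$ be generated by all capacities and the arrows $Y_{x,k}$ with $k\le m(x)$. A finite random odometer $U$ is *stopping* if $\{U=m\}\in\mathcal F_m$ for every $m$. For example, $u$ is stopping. The arrows above a stopping odometer are *fresh*: conditionally on that odometer, the used arrows and the capacities, they are independent and uniform.

**Lemma 3 (exact sampling [LL, CF]).** *With stationary capacities, $V=Q_n$ and any deterministic $\eta\ge1$, the final configuration has law $\pi_n$.*

*Proof.* First make jumps only from sites with at least two particles, until each site has exactly one. These jumps are legal and do not depend on the capacities. The shifted arrows and capacities therefore have their original law, so the final law does not depend on $\eta\ge1$. For ARW, it is $\pi_n$ by [LL].

For the SSM, every $\omega_x+u(x)$ is even. Otherwise either $x$ never jumped, or its last jump was made with at least two particles present. In both cases it would hold a particle at capacity zero. So one further step of the actual chain produces the stabilization of $\eta$ plus one particle, which has the same law. That law is therefore stationary. ∎

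### 2.2. Ejector seats

Let $B\subset V$ and $f:\partial B\to\mathbb N$. Each $y\in\partial B$ emits $f(y)$ particles along its first $f(y)$ arrows. Add those landing in $B$ to $\eta|_B$, and stabilize in $B$, removing particles that leave. Call the resulting odometer and configuration $u_B^f$ and $\sigma_B^f$. Then
$$u_B^f\text{ is increasing in }f,\qquad u_B^{u}=u|_B,\qquad\sigma_B^u=\sigma|_B.\tag{3}$$

For the equalities, note that $u|_B$ is stabilizing for the problem in $B$, so $u^u_B\le u|_B$. Conversely, replacing $u$ by $u_B^u$ on $B$ only lowers the inflow to other sites. The result is stabilizing in $V$, and so is at least $u$.

### 2.3. Martingale bounds

**Lemma 4.** *Let $U,U'$ be stopping odometers, and let $Z_x$ be positive deterministic functions with $\mathbb EZ_x(Y_{x,1})\le1$. Then*
$$\mathbb E\prod_{x\in V}\ \prod_{U(x)<k\le U'(x)}Z_x(Y_{x,k})\le1 .$$

*Proof.* We may assume that the means equal 1, and replace $U'$ by the stopping odometer $U\vee U'$. Let $\mathbb Q_m$ be the law in which each arrow $Y_{x,k}$ with $k>m(x)$ is tilted by $Z_x$. The event $\{U=m,U'=m'\}$ belongs to $\mathcal F_{m'}$, so it contributes $\mathbb Q_m(U=m,U'=m')$ to the expectation. The sum over $m'$ is at most $\mathbb Q_m(U=m)=\mathbb P(U=m)$. Now sum over $m$. ∎

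For $\psi$ supported in $V$ and any odometer $m$,
$$\langle\psi,\sigma[m]-\eta\rangle=\sum_x\sum_{k\le m(x)}\big(\psi(Y_{x,k})-\psi(x)\big).\tag{4}$$
In particular,
$$\langle\psi,\sigma-\eta\rangle=\langle\Delta\psi,u\rangle+M_\psi,\qquad M_\psi:=\sum_x\sum_{k\le u(x)}\big(\psi(Y_{x,k})-P\psi(x)\big).\tag{5}$$

**Lemma 5.** *Let $\eta,\psi$ and $g\ge0$ be deterministic, with $G_Vg\le A$. For $s,t,D>0$,*
$$\mathbb P\big(\langle g,u\rangle>2\langle\eta,G_Vg\rangle+2At\big)\le e^{-t},\tag{6}$$
$$\mathbb P\big(|M_\psi|>s,\ \langle\Gamma\psi,u\rangle\le D\big)\le2e^{-s^2/(4dD)}.\tag{7}$$

*Proof.* Apply Lemma 4 with $U=0$ and $U'=u$, followed by Markov's inequality.

For (6), put $F=G_Vg$ and $Z_x(y)=e^{g(x)/(2A)}\frac{A+F(y)}{A+F(x)}$. Its mean is $e^{g(x)/(2A)}\big(1-\frac{g(x)}{A+F(x)}\big)\le1$. By (4) applied to $\log(1+F/A)$, the product is at least $\exp\big(\langle g,u\rangle/(2A)-\langle\eta,F\rangle/A\big)$.

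For (7), take $Z_x(y)=\exp\big(\theta(\psi(y)-P\psi(x))-d\theta^2\Gamma\psi(x)\big)$ with $\theta=\pm s/(2dD)$. Its mean is at most 1 by Hoeffding's lemma. ∎

**Lemma 6.** *Let $\Lambda\subset V$ be a cube of large side $n$. Let $v$ solve $\Delta v=\sigma-\eta$ in $\Lambda$, with $v=u$ on $\partial\Lambda$. Then*
$$\mathbb P\Big(\max_{\Lambda\cup\partial\Lambda}u\le n^{2.1},\ \max_\Lambda|u-v|>n^{1.6}\Big)\le e^{-cn^{0.1}}.$$
*If $V=\Lambda$ and $\eta\le\lceil\log^2n\rceil$, then $\mathbb P(\max u>n^{2.1})\le n^de^{-n}$.*

*Proof.* For $\psi=G_\Lambda\delta_z$, (5) gives $M_\psi=u(z)-v(z)$. The function $\Gamma\psi$ is supported in $\Lambda\cup\partial\Lambda$, and its sum is $2\psi(z)\le Cn$. Apply (7) with $D=Cn^{3.1}$ and sum over $z$. For the second claim, use (6) with $g=\delta_z$ and $t=n$. ∎

## 3. Comparison with independent blocks

In Sections 3 and 4 we take $V=Q_n$, $\eta=1$ and stationary capacities, so that $\sigma\sim\pi_n$. Write $G=G_V$.

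A *weight* is a function $w:Q_n\to[0,1]$ with $|w(x)-w(y)|\le1/n$ for $x\sim y$. For $0<a<d$, consider the following property.

> **$(C_a)$** For each $\varepsilon>0$, all large $n$ and all weights $w$,
> $$\mathbb P\big(|\langle w,\sigma\rangle-\mathbb E\langle w,\sigma\rangle|>\varepsilon n^d\big)\le e^{-n^a}.$$

Since $0\le\langle w,\sigma\rangle\le n^d$, it suffices to prove this with the mean replaced by any deterministic number, which may depend on $\varepsilon,n,w$.

A *block* at scale $\ell$ is a cube $B=z+Q_\ell$ with $B\cup\partial B\subset V$. The residue of $z$ modulo $\ell+1$ divides the blocks into $(\ell+1)^d$ *grids*. Blocks in one grid are disjoint and non-adjacent, and their number is at most
$$R:=\big(n/(\ell+1)\big)^d.$$

Define the weighted density $T_B(\sigma)=\langle\varphi_B,\sigma\rangle/\langle\varphi_B,1\rangle$, and let $r_\ell$ be the mean of $T_{Q_\ell}$ under $\pi_\ell$. By (1), $\langle\varphi_B,1\rangle\ge c\ell^{d+2}$.

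Say that $u$ is *$(\varepsilon,\ell)$-close* to $f:V\to\mathbb R$ if all but at most $\varepsilon n^d$ blocks satisfy
$$\max_{\partial B}|u-f|\le\varepsilon\ell^2.\tag{8}$$

**Proposition 7.** *There is $C_0=C_0(d)$ with the following property. Fix $\varepsilon\in(0,1)$. For all sufficiently large $\ell$, all $n\ge\ell/\varepsilon$, every weight $w$ and every deterministic $f$,*
$$\mathbb P\big(u\text{ is }(\varepsilon,\ell)\text{-close to }f,\ |\langle w,\sigma-r_\ell\rangle|>C_0\varepsilon n^d\big)\le Cn^de^{-\varepsilon^2R}.$$
*If $(C_a)$ holds, the bound improves to $Cn^de^{-\varepsilon R\ell^a/2}$.*

*Proof.* **Averaging over grids.** For $B=z+Q_\ell$ put $w_B=w(z)$. The sum $\sum_Bw_B\varphi_B(x)/\langle\varphi_B,1\rangle$ lies in $[0,1]$. It equals $w(x)+O(\ell/n)$ when $x$ is farther than $\ell+1$ from $V^c$. Hence
$$\langle w,\sigma-r_\ell\rangle=\sum_Bw_B\big(T_B(\sigma)-r_\ell\big)+O(\ell n^{d-1}).\tag{9}$$

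**Cutting.** Fix a grid $\mathcal G$, and put
$$f^-=0\vee\lceil f-\varepsilon\ell^2\rceil,\qquad f^+=0\vee\lfloor f+\varepsilon\ell^2\rfloor.$$
Let $u^\pm$ equal $u_B^{f^\pm}$ on each $B\in\mathcal G$, and $f^\pm$ elsewhere in $V$. These are stopping odometers. Write $\sigma^\pm=\sigma[u^\pm]$.

Condition on the arrows outside the blocks of $\mathcal G$. By Lemma 3, for each sign the configurations $\sigma^\pm|_B$, $B\in\mathcal G$, are independent with law $\pi_\ell$. Hoeffding's inequality gives, for each sign,
$$\Big|\sum_{B\in\mathcal G}w_B\big(T_B(\sigma^\pm)-r_\ell\big)\Big|\le2\varepsilon R\tag{10}$$
except with probability $2e^{-8\varepsilon^2R}$.

Suppose $(C_a)$ holds. By (1) and (2), $c\varphi_{Q_\ell}/\ell^2$ is a weight on $Q_\ell$. So each block has $|T_B(\sigma^\pm)-r_\ell|>\varepsilon$ with probability at most $e^{-\ell^a}$. If (10) fails, at least $\varepsilon R$ blocks do so. This has probability at most $2^Re^{-\varepsilon R\ell^a}$.

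**Comparing the cut and uncut systems.** Put $\xi^B_{x,k}=\varphi_B(Y_{x,k})-\varphi_B(x)$. By (2), $|\xi^B_{x,k}|\le C\ell$. Define
$$D_B^-=\sum_{x\in B}\ \sum_{u^-(x)<k\le u(x)}\xi^B_{x,k},\qquad D_B^+=\sum_{x\in B}\ \sum_{u(x)<k\le u^+(x)}\xi^B_{x,k}.$$

Suppose $B\in\mathcal G$ satisfies (8). By (3), $u^-\le u\le u^+$ on $B\cup\partial B$. Subtract the identities (4) for these odometers, with $\psi=\varphi_B$. Each of the $2d\ell^{d-1}$ sites of $\partial B$ contributes at most $2\varepsilon\ell^2$ terms, each of size at most $C\ell$. Therefore
$$T_B(\sigma^+)-C\varepsilon-\frac{C(D_B^+)_+}{\ell^{d+2}}\ \le\ T_B(\sigma)\ \le\ T_B(\sigma^-)+C\varepsilon+\frac{C(D_B^-)_+}{\ell^{d+2}}.\tag{11}$$

For $x\in B$, the variable $\xi^B_{x,k}$ has mean $-1$. By Hoeffding's lemma, $\mathbb E\exp(c\,\xi^B_{x,k}/\ell^2)\le1$ for small $c$. For each sign and each fixed $\mathcal S\subset\mathcal G$, Lemma 4 now gives
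$$\mathbb P\Big(\sum_{B\in\mathcal S}D_B^\pm>\varepsilon\ell^{d+2}R\Big)\le e^{-c\varepsilon\ell^dR}.$$
A union bound over $\mathcal S$ shows that
$$\sum_{B\in\mathcal G}(D_B^\pm)_+\le\varepsilon\ell^{d+2}R\tag{12}$$
except with probability $2^Re^{-c\varepsilon\ell^dR}$.

**Conclusion.** For large $\ell$, the probability that (10) or (12) fails for some grid and sign is within the stated bounds. Suppose they all hold and $u$ is close to $f$. Insert (11) in (9), and use $(\ell+1)^dR=n^d$. The blocks violating (8) cause an additional error of at most $\varepsilon n^d$. We obtain $|\langle w,\sigma-r_\ell\rangle|\le C_0\varepsilon n^d$. ∎

## 4. Concentration of the stationary density

### 4.1. A scale with little entropy

**Proposition 8.** *$(C_{1/20})$ holds.*

*Proof.* Fix $\varepsilon\in(0,1)$ and a large integer $K=K(\varepsilon)$. Use the norm $\|g\|^2=n^{-d}\sum_Vg^2$. For $1\le j\le2K^4+1$, set
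$$\ell_j=K^j\lfloor n^{0.9}\rfloor,\qquad I_j=\big(K^{-1}\ell_j^{-2},\,K\ell_j^{-2}\big].$$

Call $j$ *good* for $\sigma$ if the projection of $\sigma$ onto the eigenspaces of $-\Delta$ with eigenvalues in $I_j$ has norm at most $K^{-2}$. The intervals $I_j$ are disjoint and $\|\sigma\|\le1$. So, for every $\sigma$, more than half of the indices are good.

**Counting.** Fix $j$ and write $\ell=\ell_j$. Let $\Pi$ project onto the eigenvalues at most $K^{-1}\ell^{-2}$. If $j$ is good for $\sigma$, then
$$\|G\sigma-G\Pi\sigma\|\le K\ell^2\cdot K^{-2}+\ell^2/K=2\ell^2/K.$$

The vector $G\Pi\sigma$ lies in an ellipsoid with semi-axes $1/\mu_i\ge K\ell^2$, $i\le p$. By (1),
$$p\le p_0:=CK^{-d/2}(n/\ell)^d.$$
By volume comparison, this ellipsoid has an $(\ell^2/K)$-net with at most $\prod_{i\le p}3K/(\mu_i\ell^2)$ points. By (1), the logarithm of this number is at most
$$\sum_{i\le p_0}\log\big(CK^2(p_0/i)^{2/d}\big)\le Cp_0\log K\le\varepsilon^2R/2,$$
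provided $K$ is large.

Thus the configurations for which $j$ is good split into at most $e^{\varepsilon^2R/2}$ classes, within each of which $\|G(\sigma-\sigma')\|\le6\ell^2/K$. Choose a representative $\sigma'$ of each class. Let $\mathcal N_j$ be the deterministic family of the functions $G(1-\sigma')$.

**From mean square to most blocks.** Let $\sigma'$ represent $\sigma$, and put $g=G(\sigma-\sigma')$ and $t=\lfloor\varepsilon\ell^2/4\rfloor$. Let $P_V$ be the killed walk operator and $p_t$ the free transition kernel. Since $|\Delta g|\le1$ in $V$,
$$|g|\le t+|P_V^tg|,\qquad|P_V^tg(x)|^2\le\sum_yp_t(x-y)g(y)^2.$$

The Gaussian bound $p_t(z)\le Ct^{-d/2}e^{-c|z|^2/t}$ gives $\sum_B\max_{x\in\partial B}p_t(x-y)\le C_\varepsilon$ for every $y$. Hence
$$\sum_B\max_{\partial B}|P_V^tg|^2\le C_\varepsilon n^d\ell^4/K^2.$$
For large $K$, all but at most $\varepsilon n^d$ blocks therefore have $\max_{\partial B}|g|\le\varepsilon\ell^2/2$.

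**Union bound.** By Lemma 6, $|u-G(1-\sigma)|\le n^{1.6}$ everywhere, except with probability $e^{-cn^{0.1}}$. For large $n$ we have $n^{1.6}\le\varepsilon\ell_j^2/2$. On this event, for every good $j$, the odometer $u$ is $(\varepsilon,\ell_j)$-close to a member of $\mathcal N_j$.

Apply Proposition 7 to every $j$ and every member of $\mathcal N_j$. Here $R\ge c_\varepsilon n^{0.1}$. Except with probability $e^{-c_\varepsilon n^{0.1}}$, every good $j$ satisfies
$$|\langle w,\sigma\rangle-r_{\ell_j}\langle w,1\rangle|\le C_0\varepsilon n^d.$$
More than half of the indices are good. So $\langle w,\sigma\rangle$ is within $C_0\varepsilon n^d$ of the median of the deterministic numbers $r_{\ell_j}\langle w,1\rangle$. ∎

### 4.2. Improving the exponent

**Proposition 9.** *$(C_a)$ implies $(C_{a'})$ for every $0<a'<2ad/(a+d)$. Consequently, $(C_a)$ holds for every $0<a<d$.*

*Proof.* Choose $\beta\in(d/(a+d),1)$ such that
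$$\gamma:=d(1-\beta)+a\beta>a'.$$
Then $\beta>1/2$ and $2d(1-\beta)<\gamma$. So we can choose $\tau\in(0,2\beta-1)$ with $d(1-\tau)<\gamma$. Fix $a''\in(a',\gamma)$, and put
$$\ell=\lfloor n^\beta\rfloor,\qquad S=n^{2\tau},\qquad N=\lceil n^{a''}\rceil,\qquad h=n\sqrt S\log^3n=o(\ell^2).$$
Let $H_t$ be the Dirichlet heat semigroup of $\Delta$ on $V$.

**Few sites have $|u-H_Su|>h$.** Fix $s:V\to\{-1,0,1\}$ with exactly $N$ nonzero values, and put $\psi=\int_0^SH_ts\,dt$. Then
$$\|\psi\|_\infty\le S,\qquad\sum|\psi|\le SN,\qquad-\Delta\psi=s-H_Ss\ \text{ in }V.$$
It follows that $G\Gamma\psi=-\psi^2-2G(\psi\Delta\psi)\le4G|\psi|$. By (1),
$$G\Gamma\psi\le Cn^2S,\qquad\langle1,G\Gamma\psi\rangle\le Cn^2SN.$$

Take $t=N\log^2n$. By (6) and then (7), except with probability $3e^{-t}$,
$$\langle\Gamma\psi,u\rangle\le Cn^2St\qquad\text{and}\qquad|M_\psi|\le Cn\sqrt S\,t.$$
On this event, (5) gives
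$$\langle s,u-H_Su\rangle=\langle\psi,1-\sigma\rangle+M_\psi\le SN+Cn\sqrt S\,t<Nh.$$
There are at most $(2n^d)^N$ choices of $s$. So, except with probability $e^{-N}$, fewer than $N$ sites have $|u-H_Su|>h$.

**Counting.** By (6),
$$\mathbb P\Big(\sum u>n^{d+3}\Big)\le e^{-cn^{d+1}}.\tag{13}$$
Assume that neither exceptional event occurs. Expand $H_Su$ in an eigenbasis orthonormal for $\langle\cdot,\cdot\rangle$. Discard the modes with $\mu_iS>\log^2n$, and round the other coefficients to multiples of $n^{-d}$. This changes $H_Su$ by at most 2 at each site. By (1), at most $Cn^{d(1-\tau)}\log^dn$ modes remain.

At the fewer than $N$ exceptional sites, replace the resulting value by the exact value of $u$. We obtain a function $f$ with $\|u-f\|_\infty\le h+2$. It belongs to a deterministic family whose cardinality has logarithm at most
$$C\big(n^{d(1-\tau)}\log^dn+N\big)\log n=o(n^\gamma).$$

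Since $R\ell^a\ge cn^\gamma$, the second bound of Proposition 7 can be summed over this family. This proves $(C_{a'})$. The last assertion follows from Proposition 8, because the iterates of $a\mapsto2ad/(a+d)$ converge to $d$. ∎

### 4.3. The limit and volume-order bounds

**Proposition 10.** *There is a constant $\rho_*$ such that Theorem 1(a) holds with $\rho_*$ in place of $\rho_c$.*

*Proof.* For $|\theta|\le1$, put $L_n(\theta)=n^{-d}\log\mathbb E_{\pi_n}e^{\theta|\sigma|}\in[-1,1]$.

Let $\ell$ be large and $\ell^2\le n\le\ell^4$. Fix one grid, and let $V_0$ be the set of sites of $V$ outside its blocks. Then $|V_0|\le Cn^d/\ell$. For each deterministic choice of boundary data on $V_0$, the cut blocks are independent with law $\pi_\ell$. Summing over the values of $u|_{V_0}$, and using (3) and (13), gives
$$e^{n^dL_n(\theta)}\le(n^{d+3}+1)^{|V_0|}\,e^{2|V_0|}\,e^{n^dL_\ell(\theta)}+e^{n^d-cn^{d+1}}.$$
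Hence
$$L_n(\theta)\le L_\ell(\theta)+C\ell^{-1}\log\ell.\tag{14}$$
Iterating along $\ell,\ell^2,\ell^4,\dots$ extends (14), with a larger $C$, to all $n\ge\ell^2$.

Put $\rho_\ell=\ell^{-d}\mathbb E_{\pi_\ell}|\sigma|$. Fix $\varepsilon>0$, take $\ell$ large, and set $\theta=\ell^{-2/3}$. By $(C_{d-1/2})$,
$$\mathbb E_{\pi_\ell}e^{\pm\theta(|\sigma|-\rho_\ell\ell^d)}\le e^{\theta\varepsilon\ell^d}+e^{\ell^{d-2/3}-\ell^{d-1/2}}\le2e^{\theta\varepsilon\ell^d}.$$
By (14), $L_n(\pm\theta)\le\theta(\pm\rho_\ell+2\varepsilon)$ for all $n\ge\ell^2$. Chernoff's bound now gives
$$\pi_n\big(\,\big|\,n^{-d}|\sigma|-\rho_\ell\big|>3\varepsilon\big)\le2e^{-\theta\varepsilon n^d}.$$

In particular, $\limsup_n|\rho_n-\rho_\ell|\le3\varepsilon$. As $\varepsilon$ is arbitrary, $\rho_n$ converges to some $\rho_*$. Since $|\rho_*-\rho_\ell|\le3\varepsilon$, the last display proves the claim. ∎

We prove the remaining statements with $\rho_*$ in place of $\rho_c$. Theorem 1(d), applied to Poisson configurations, then identifies $\rho_*=\rho_c$.

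## 5. A local law for arbitrary initial states

From now on, the SSM parities need not be uniform.

**Lemma 11.** *Let $B$ be a cube of large side $\ell$, initially holding a deterministic configuration of at least $\ell^{7d}$ particles. Its stabilization satisfies $\mathbb P(\sigma\in E)\le3\pi_\ell(E)+e^{-c\ell^{2d}}$ for every $E$.*

*Proof.* A walk from any $x\in B$ hits any given $y\in B$ before leaving with probability at least $q=c\ell^{-3d}$. Indeed, the killed continuous-time kernel is a product of one-dimensional kernels. At time $C\ell^2$, the first term dominates each sine expansion, because $|\sin k\alpha|\le k\sin\alpha$ on $[0,\pi]$. So each factor is at least $c\ell^{-3}$.

Keep one particle at each occupied site. Release the others one at a time, letting each walk until it finds an empty site or leaves $B$. These jumps are legal whatever the capacities.

While an empty site remains, a batch of $\ell^{5d}$ walkers fills at least one, except with probability $e^{-q\ell^{5d}}$. So after $\ell^d$ batches the cube is full, except with probability $e^{-c\ell^{2d}}$.

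Condition on such a history. At least $\ell^{5d}$ walkers remain, and they perform independent walks until they leave. Afterwards each site holds one particle, and the unused arrows are fresh. For ARW, Lemma 3 finishes the proof.

For the SSM we must also control the parities. Let $\varnothing\ne A\subsetneq B$, and let $\chi_A(x)$ be the expectation of $(-1)^{\#\{\text{jumps from }A\}}$ for a killed walk from $x$. Choose neighbours $y\in A$ and $z\in B\setminus A$.

The initial loop $y\to z\to y$ has probability $p=(2d)^{-2}$ and changes the sign. Thus $|\chi_A(y)+p\chi_A(y)|\le1-p$. By the strong Markov property, $|\chi_A(x)|\le1-pq$ for all $x$.

By Fourier inversion on $(\mathbb Z/2\mathbb Z)^B$, each parity vector now has conditional probability at most
$$2^{-|B|}\big(2+2^{|B|}e^{-pq\ell^{5d}}\big)\le3\cdot2^{-|B|}.$$
Lemma 3 again finishes the proof. ∎

**Proposition 12 (local law).** *For each $\varepsilon>0$ there is $c>0$ such that, for all large $\ell$, every cube $B$ of side $\ell$, every finite $V\supset B$ and every deterministic $\eta$,*
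$$\mathbb P\Big(\max_Bu>\ell^{10d},\ \ \max_{\partial B}u\le e^{c\ell},\ \ |\ell^{-d}\sigma(B)-\rho_*|>\varepsilon\Big)\le e^{-c\ell^d}.$$

*Proof.* Fix boundary data $f$ and condition on the arrows on $\partial B$. If the problem in $B$ has fewer than $\ell^{7d}$ particles, then (6) with $g=1$ gives $\mathbb P(\max u_B^f>\ell^{10d})\le e^{-\ell^{7d}}$. Otherwise, Lemma 11 and Proposition 10 show that the density of $\sigma_B^f$ is within $\varepsilon$ of $\rho_*$, except with probability $e^{-c_1\ell^d}$, where $c_1=c_1(\varepsilon)>0$.

There are at most $(e^{c\ell}+1)^{2d\ell^{d-1}}$ choices of $f\le e^{c\ell}$. Take $c$ small compared with $c_1$, sum over $f$, and use (3). ∎

*Proof of Theorem 1(b).* Sample $\pi_n$ by Lemma 3 from $\eta\equiv n^{10d}+2$. Then $u>\ell^{10d}$ everywhere in $Q_n$. By (6), $u\le n^{11d+3}$ except with probability $e^{-n^d}$. Proposition 12 applies once $\ell\ge C\log n$. ∎

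## 6. Identifying the critical density

Let $\eta$ be as in Theorem 1(d). Put $\Lambda_n=\{1-\lceil n/2\rceil,\dots,\lfloor n/2\rfloor\}^d$ and $\Omega=(-\frac12,\frac12)^d$. At scale $n$, set $\ell=\lceil\log^2n\rceil$ and $h=n^{1.6}$.

Fix $\varepsilon>0$. Stabilize in a finite $V\supset\Lambda_n$, and define $v$ on $\Lambda_n\cup\partial\Lambda_n$ as in Lemma 6. For large $n$, uniformly in $V$, the following hold together with probability at least $1-n^{-2}$.

- **(G1)** On $\Lambda_n$ we have $\eta\le\ell$. The average of $\eta$ on every $\ell$-cube in $\Lambda_n$ is within $\varepsilon$ of $\rho$.
- **(G2)** Suppose $u\le n^{2.1}$ on $\Lambda_n\cup\partial\Lambda_n$. Then $|u-v|\le h$ on $\Lambda_n$, and every $\ell$-cube in $\Lambda_n$ on which $\max u\ge h$ has $\sigma$-density within $\varepsilon$ of $\rho_*$.
- **(G3)** If $V=\Lambda_n$, then $u\le n^{2.1}$.

(G1) follows from Chernoff bounds. (G2) and (G3) follow from Lemma 6 and Proposition 12, conditionally on any $\eta$ that is at most $\ell$ on $\Lambda_n$.

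### 6.1. Fixation when $\rho<\rho_*$

Take $\varepsilon=(\rho_*-\rho)/4$. Let $\bar v(y)$ be the average of $v$ on $B_y=y+Q_\ell$. Suppose (G1) and the conclusions of (G2) hold. If $B_y\subset\Lambda_n$, then
$$\bar v(y)>2h\ \Longrightarrow\ \Delta\bar v(y)\ge2\varepsilon,\tag{15}$$
$$\bar v(y)\le2h\ \Longrightarrow\ \max_{B_y}u\le3h\ell^d\le n^{1.7}.\tag{16}$$
For (15), note that $\max_{B_y}u>h$ and that $\Delta\bar v(y)$ is the average of $\sigma-\eta$ on $B_y$. For (16), use $u\ge0$.

**The largest scale.** Let $V=\Lambda_n$, and assume (G1)–(G3). Maximize $\bar v(y)$ over $B_y\subset\Lambda_n$. If the maximizing cube is adjacent to $\partial\Lambda_n$, then $\bar v(y)\le Cn\ell^2\le2h$ by (2). Otherwise $\Delta\bar v(y)\le0$, and (15) again gives $\bar v(y)\le2h$. By (16),
$$\max u\le n^{1.7}.\tag{17}$$

**Descending through scales.** Let $n$ be a large power of 2 with $\Lambda_n\subset V$. Let $E_n$ be the event that $u\le\varepsilon n^2/100$ on $\Lambda_n\cup\partial\Lambda_n$. We claim that $E_n$, (G1) and (G2) imply $E_{n/2}$.

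Let $B_{y_0}$ contain a given point of $\Lambda_{n/2}\cup\partial\Lambda_{n/2}$, and suppose $\bar v(y_0)>2h$. Maximize
$$\bar v(y)-\varepsilon|y-y_0|^2\qquad\text{over }\|y-y_0\|_\infty\le n/8.$$
All these cubes $B_y$ lie in $\Lambda_n$. Where $\|y-y_0\|_\infty=n/8$, the function is at most $\varepsilon n^2/100+h-\varepsilon n^2/64<0$.

So the maximum is attained at an interior point. There $\bar v>2h$ and $\Delta\bar v\le\varepsilon$, contradicting (15). Hence $\bar v(y_0)\le2h$, and (16) proves the claim.

Now take $V=\Lambda_N$, with $N\ge n$ a power of 2. Starting from (17) and descending gives
$$\mathbb P\big(u(0)>\varepsilon n^2/100\big)\le2n^{-2},$$
uniformly in $N$. Therefore $\eta$ fixates almost surely.

### 6.2. Activity when $\rho>\rho_*$

Write $u_n,\sigma_n$ for the stabilization in $\Lambda_n$. We prove that, almost surely,
$$\liminf_{n\to\infty}\ n^{-2}\min_{x\in n\mathcal K\cap\mathbb Z^d}u_n(x)>0\quad\text{for every closed cube }\mathcal K\subset\Omega.\tag{18}$$
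This implies activity, and so completes the proof of Theorem 1(d).

By monotonicity we may truncate $\eta$ at a level $L\ge2$, keeping its mean $\rho$ above $\rho_*$. Take $\varepsilon=\min(1,(\rho-\rho_*)/3)$, and put $v_n=G_{\Lambda_n}(\eta-\sigma_n)$.

Call the stabilization at scale $n$ *regular* if $|u_n-v_n|\le h$, and if $\sigma_n-\eta$ has average at most $-\varepsilon$ on every $\ell$-cube in $\Lambda_n$ where $\max u_n\ge h$. For large $n$, this has probability at least $1-n^{-2}$.

The same bound holds after conditioning on $\{\eta\ge2\text{ on }\Lambda_{n_0}\}$, uniformly in $n_0$. Indeed, this conditioning increases $\eta$ stochastically and keeps it at most $L$, and only the lower bound on averages in (G1) is needed.

**Claim.** *Every sequence of regular realizations with $n\to\infty$ has a subsequence along which $n^{-2}u_n(\lfloor ny\rfloor)$ converges uniformly to a continuous function $W$. Either $W\equiv0$, or $W>0$ throughout $\Omega$ and $W(0)\ge\varepsilon/4$.*

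*Proof.* By (2), Arzelà–Ascoli and $|u_n-v_n|\le h$, there is a subsequential limit $W\ge0$ that vanishes on $\partial\Omega$. Put $\mathcal L=\frac1{2d}\sum_i\partial_i^2$. Summation by parts against test functions gives, in the sense of distributions,
$$|\mathcal LW|\le L\ \text{ in }\Omega,\qquad\mathcal LW\le-\varepsilon\ \text{ in }\{W>0\}.$$
For the second inequality, cover the support of a nonnegative test function by disjoint $\ell$-cubes. For large $n$, we have $u_n\ge h$ on all of them.

By elliptic regularity, the second derivatives of $W$ lie in $L^2_{\rm loc}$. The gradient of a Sobolev function vanishes almost everywhere on each of its level sets [GT, Lemma 7.7]. Applying this twice gives $\mathcal LW=0$ almost everywhere on $\{W=0\}$.

Thus $W$ is superharmonic, so it is identically zero or strictly positive in $\Omega$. In the second case $\mathcal LW\le-\varepsilon$ in all of $\Omega$. Comparison with $\varepsilon(\frac14-|y|^2)$ gives $W(0)\ge\varepsilon/4$. ∎

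It follows from the Claim that, for large $n$, no regular realization has
$$n^{-2}u_n(0)\in[\varepsilon/16,\ \varepsilon/8].\tag{19}$$

Take $n_0$ large. With positive probability, $\eta\ge2$ on $\Lambda_{n_0}$ and all scales $n\ge n_0$ are regular. On this event $v_{n_0}\ge\varphi_{\Lambda_{n_0}}$, so by (1),
$$u_{n_0}(0)\ge n_0^2/4-n_0^{1.6}>\varepsilon n_0^2/8.$$
Since $u_{n+1}(0)\ge u_n(0)$, the sequence $n^{-2}u_n(0)$ cannot jump down across the interval (19). So $\liminf n^{-2}u_n(0)>0$ with positive probability.

By ergodicity, almost surely some translate of this event occurs. Monotonicity in the domain then gives a site $x$ with $\liminf n^{-2}u_n(x)>0$. By Borel–Cantelli, all large scales are regular. Every subsequential limit $W$ therefore has $W(0)>0$, and hence is positive throughout $\Omega$. This proves (18). ∎

### 6.3. The hockey stick

First stabilize i.i.d. Poisson$(\rho)$ particles in $\Lambda_n$.

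Suppose $\rho>\rho_*$. By (18), (G2) and (G3), with high probability every $\ell$-cube in $n\mathcal K$ has density within $\varepsilon$ of $\rho_*$. As $\mathcal K$ and $\varepsilon$ are arbitrary, $n^{-d}|\sigma|\to\rho_*$ in probability.

Suppose $\rho<\rho_*$. By (17), $|v|\le2n^{1.7}$ with high probability. For $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$, summation by parts gives
$$\sum_x\chi(x/n)(\sigma-\eta)(x)=O(n^{d-0.3}).$$
Together with $|\sigma|\le|\eta|$, this gives $n^{-d}|\sigma|\to\rho$ in probability.

By the abelian property, this stabilization has the law of the driven chain at an independent Poisson$(\rho n^d)$ time. The number of particles lost by time $t$ is nondecreasing in $t$. Sandwiching $\lceil\rho n^d\rceil$ between Poisson times with nearby parameters different from $\rho_*$ proves Theorem 1(c). ∎

## 7. The torus

We prove Theorem 2. We may assume $|\eta|\le n^d$, since otherwise $\mathcal J=\infty$. Set $u\equiv\infty$ if no stabilizing odometer exists. Least action and (3) hold on the torus, and (6) holds on its proper subsets.

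For a site $o$ and an integer $m\ge n^d$, let $o$ emit $m$ particles and then act as an ejector seat. Stabilize all other sites. Call the resulting odometer $u^{o,m}$, with $u^{o,m}(o)=m$. Mean hitting times on the torus are at most $Cn^{d+1}$, so (6) gives
$$\mathbb P\Big(\sum u^{o,m}>n^{d+2}m\Big)\le e^{-n^d}.\tag{20}$$
Let $B=Q_{n-1}$, viewed inside the torus.

**Proof of (a).** Take $o\in\partial B$ and $m=n^{11d}$. Except with probability $e^{-cm}$, a fixed neighbour of $o$ in $B$ receives at least $m/(4d)$ particles. Then $\max_Bu^{o,m}>n^{10d}$.

The proof of Proposition 12 covers all boundary data up to $e^{c(n-1)}$ simultaneously. So, by (20), it applies to $u^{o,m}$. Except with probability $e^{-cn^d}$, the cube $B$ ends with more than $\rho n^d\ge|\eta|$ particles.

The values of $\sigma[u^{o,m}]$ sum to $|\eta|$ and are nonnegative off $o$. Hence the value at $o$ is negative, and $u^{o,m}$ is stabilizing on the whole torus. Least action and (20) give the result.

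**Proof of (b).** For ARW, the number of particles retained in $B$ from any deterministic configuration $\zeta$ is stochastically at most that under $\pi_{n-1}$. We recall the argument from [F]. Start from $\zeta+1_B$, force the added particles to walk out, and then stabilize $\zeta$ with the shifted stacks. By least action, this loses at least as many particles as legal stabilization, whose outcome has law $\pi_{n-1}$.

Sum over boundary data on $\partial B$, and use (3) and Proposition 10. For every fixed $C$ and large $n$,
$$\mathbb P(\mathcal J\le n^C)\le(n^C+1)^{dn^{d-1}}\,\pi_{n-1}\big(|\sigma|\ge\rho n^d-dn^{d-1}\big)\le e^{-cn^d}.\tag{21}$$

Let an auxiliary walker follow the arrows from the origin, and let $U_j$ be its odometer at its $j$-th return. These are stopping odometers, independent of the capacities, and $\sigma[U_j]=\eta$.

Put $m=n^{2d+2}$. The hitting time bound gives $\sum U_1\le m$ except with probability $e^{-n^d}$. If $u(o)\le m$ for some $o$, then $u\le u^{o,m}$ by (3). So (20) and (21) give
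$$\mathbb P(u\not\ge U_1)\le e^{-c'n^d}$$
for some $c'>0$.

Let $u^{(j)}$ stabilize $\eta$ using the arrows and capacities shifted by $U_j$. The pair $(u^{(j)},U_{j+1}-U_j)$ has the law of $(u,U_1)$. If $u$ is finite and $u\ge U_j$, then $u-U_j$ is stabilizing for the shifted system, so $u\ge U_j+u^{(j)}$. By induction,
$$\mathbb P(u\not\ge U_J)\le Je^{-c'n^d}.$$
Since $\sum U_J\ge J$, taking $J=\lceil e^{c'n^d/2}\rceil$ completes the proof. ∎

## References

- [AFG] A. Asselah, N. Forien, A. Gaudillière, *The critical density for activated random walks is always less than 1*, arXiv:2210.04779.
- [CF] C. Campailla, N. Forien, *Stochastic Sandpile Model: exact sampling and complete graph*, arXiv:2507.01572.
- [CFT] C. Campailla, N. Forien, L. Taggi, *The critical density of the Stochastic Sandpile Model*, arXiv:2410.18905.
- [CKSU] C. Campailla, R. Kaiser, E. Sava-Huss, J. Überbacher, *Stochastic sandpile on ℤ mixes in linear time*, arXiv:2612.07571.
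- [DMVZ] R. Dickman, M. A. Muñoz, A. Vespignani, S. Zapperi, *Paths to self-organized criticality*, Braz. J. Phys. 30 (2000).
- [F] N. Forien, *A new proof of superadditivity and of the density conjecture for Activated Random Walks on the line*, arXiv:2502.02579.
- [FG] N. Forien, A. Gaudillière, *Active phase for activated random walks on the lattice in all dimensions*, arXiv:2203.02476.
- [GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer.
- [HHRR] C. Hoffman, Y. Hu, J. Richey, D. Rizzolo, *Active phase for the stochastic sandpile on ℤ*, arXiv:2212.08293.
- [HJJ1] C. Hoffman, T. Johnson, M. Junge, *The density conjecture for activated random walk*, arXiv:2406.01731.
- [HJJ2] C. Hoffman, T. Johnson, M. Junge, *The hockey-stick conjecture for activated random walk*, arXiv:2411.02541.
- [JJM] T. Johnson, M. Junge, J. Meisel, *Stationary activated random walk: regularity, heavy tails, and remixing*, arXiv:2609.31843.
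- [JKM] M. Junge, H. Kaufman, J. Meisel, *Scaling limit and density conjecture for activated random walk on the complete graph*, arXiv:2604.04747.
- [JMT] A. Járai, C. Mönch, L. Taggi, *The number of particles in activated random walk on the complete graph*, arXiv:2304.10169.
- [LL] L. Levine, F. Liang, *Exact sampling and fast mixing of activated random walk*, Electron. J. Probab. 29 (2024).
- [LS] L. Levine, V. Silvestri, *Universality conjectures for activated random walk*, Probab. Surveys 21 (2024).
- [RS] L. Rolla, V. Sidoravicius, *Absorbing-state phase transition for driven-dissipative stochastic dynamics on ℤ*, Invent. Math. 188 (2012).
- [RSZ] L. Rolla, V. Sidoravicius, O. Zindy, *Universality and sharpness in activated random walks*, arXiv:1707.06081.
- [RT] L. Rolla, L. Tournier, *Non-fixation for biased activated random walks*, Ann. Inst. H. Poincaré Probab. Statist. 54 (2018).
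- [ST] V. Sidoravicius, A. Teixeira, *Absorbing-state transition for stochastic sandpiles and activated random walks*, Electron. J. Probab. 22 (2017).
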